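\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\hD}{\widehat D}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Failure of null controllability for the heat equation on a Lipschitz domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
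\maketitle

\begin{abstract}
\noindent In every dimension $n\ge3$ we construct a bounded Lipschitz domain on which the Dirichlet heat equation is not null controllable, in any time, from any relatively compact open subset. The same holds for parabolic equations with a complex principal part, and the Lebeau--Robbiano spectral inequality fails as well. The proof starts from a pointwise weighted identity, which gives a global Carleman estimate on a thin corrugated ring. By duality, this estimate produces Dirichlet quasimodes of frequency $\lambda$ that are supported near the boundary and have error $e^{-\lambda^\alpha}$, for any prescribed $\alpha$.
\end{abstract}

\noindent{\bf Mathematics Subject Classification}. Primary 93B05; Secondary 93B07, 35K05, 35J05, 35B60.

\medskip
\noindent{\bf Key Words}. Null controllability, Lipschitz domain, weighted identity, Carleman estimate, spectral inequality, quasimode.

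\section{Introduction and main results}

Let $T>0$, $b\in\R$, and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. By this we mean that, near each boundary point and after a rotation, $\Omega$ is the region above a Lipschitz graph. Let $\omega\subset\Omega$ be open and non-empty, with characteristic function $\chi_\omega$. Put
$$\cH(\Omega)=\{\varphi\in H_0^1(\Omega):\ \Delta\varphi\in L^2(\Omega)\}.$$
We consider the controlled system
\begin{equation}\label{heat}
\begin{cases}
(1+ib)u_t-\Delta u=\chi_\omega f&\text{in }(0,T)\times\Omega,\\
u=0&\text{on }(0,T)\times\partial\Omega,\\
u(0)=u^0&\text{in }\Omega,
\end{cases}
\end{equation}
which is the heat equation when $b=0$. It is null controllable if for each $u^0\in L^2(\Omega)$ some $f\in L^2((0,T)\times\omega)$ gives $u(T)=0$. By duality, this is equivalent to the observability estimate
\begin{equation}\label{obs}
\|\varphi(T)\|_{L^2(\Omega)}\le C\|\varphi\|_{L^2((0,T)\times\omega)},\qquad
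\varphi(t)=e^{t\Delta/(1-ib)}\varphi^0,\quad\varphi^0\in L^2(\Omega).
\end{equation}

The question is whether this property holds on every Lipschitz domain. We show that it does not.

\begin{theorem}\label{main}
Let $n\ge3$. There are a bounded Lipschitz domain $\Omega\subset\R^n$ and a compact set $\Gamma_0\subset\partial\Omega$, which is a circle when $n=3$, with the following property. For every $T>0$, every $b\in\R$ and every open $\omega\subset\Omega$ with $\overline\omega\cap\Gamma_0=\emptyset$, system \eqref{heat} is not null controllable. In particular, this applies to every $\omega\Subset\Omega$.
\end{theorem}

Theorem \ref{main} follows from the existence of very accurate quasimodes.

\begin{theorem}\label{quasi}
Let $n\ge3$ and $\alpha\ge1$. There are a bounded Lipschitz domain $\Omega\subset\R^n$, a compact set $\Gamma_0\subset\partial\Omega$ (a circle when $n=3$), numbers $\lambda_j\to\infty$ and functions $\psi_j\in\cH(\Omega)$ such that
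$$\|\psi_j\|_{L^2(\Omega)}=1,\qquad \|(\Delta+\lambda_j^2)\psi_j\|_{L^2(\Omega)}\le e^{-\lambda_j^\alpha},\qquad
\sup_{X\in\supp\psi_j}\dist(X,\Gamma_0)\to0.$$
\end{theorem}

\begin{corollary}\label{cor}
Let $\alpha$, $\Omega$, $\Gamma_0$ and $\lambda_j$ be as in Theorem \ref{quasi}.

{\rm(i)} Let $\overline\omega\cap\Gamma_0=\emptyset$. For large $j$ there is a non-zero sum $f_j$ of Dirichlet eigenfunctions of $\Omega$, with eigenvalues in $[\lambda_j^2-1,\lambda_j^2+1]$, such that
$$\|f_j\|_{L^2(\omega)}\le2e^{-\lambda_j^\alpha}\|f_j\|_{L^2(\Omega)}.$$

{\rm(ii)} Let $n=3$. There is a Lipschitz obstacle with connected complement whose outgoing Dirichlet resolvent, truncated to a fixed ball, has $L^2$ norm at least $e^{\lambda_j^\alpha}$ at the frequency $\lambda_j$.
\end{corollary}

On smooth domains, null controllability of the heat equation from an arbitrary open set is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}. Fu \cite{Fu} treated $b\neq0$ on $C^2$ domains. The spectral inequality of \cite{JL,LZ} states that $\|f\|_{L^2(\Omega)}\le Ce^{C\lambda}\|f\|_{L^2(\omega)}$ for sums of eigenfunctions with eigenvalues at most $\lambda^2$. Burq \cite{Bu} proved the bound $Ce^{C\lambda}$ for the truncated resolvent outside any smooth obstacle.

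The closest earlier work is that of Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}. They proved the spectral inequality and null controllability on Lipschitz domains that are in addition \emph{locally star-shaped}. This class contains $C^1$ domains, convex domains and Lipschitz polyhedra. For recent results with rough potentials and measurable observation sets on $C^2$ domains, see \cite{WZ}. As far as we know, the case of a general Lipschitz domain has remained open. Our results show that the extra hypothesis of \cite{AEWZ} cannot be dropped when $n\ge3$. The Lipschitz constant of our domain is large and depends on $\alpha$. We do not treat $n=2$.

Our starting point is the method of \cite{Fu}, in which one pointwise weighted identity, with a free auxiliary function, generates the Carleman estimates. Here we use the resulting estimate to construct solutions. The domain is a cylinder with a sequence of thin rings attached to it. One wall of each ring carries fine teeth that run along spirals. A suitable wave which decays along this wall also decays away from it, and this allows a Carleman weight whose slope grows rapidly across the ring. By duality, we correct an approximate solution by means of sources placed just outside the ring. Finally we move the walls slightly, onto the zero set of the corrected solution. A single direction field, close to that of the spirals, is transversal to all the walls, and so the domain is Lipschitz.

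Several ingredients have predecessors. Solving equations by duality from a Carleman estimate is H\"ormander's method \cite{Ho}. Chains of waves of increasing frequency occur in the counterexamples of Pli\'s \cite{Pl} and Meshkov \cite{Me}. Concentrated solutions were used to test observability estimates in \cite{CZ,DZZ}. In those examples the coefficients are at one's disposal, whereas here only the boundary is. Explicit waves over a right-angled sawtooth are classical in the theory of gratings \cite{MS}. Small corrections of a wall were used by Nazarov \cite{Na} to preserve trapped modes.

Section 2 contains the weighted identity and two consequences. In Section 3 we construct the weight, and in Section 4 the approximate solutions. Section 5 gives the global Carleman estimate. The main results are proved in Section 6.

\section{A weighted identity and its applications}

In Sections 2--5 we work in $\R^3$, and $P=\Delta+\lambda^2$. Functions are real unless the contrary is clear, and $\Phi''$ is the Hessian of $\Phi$. The next lemma is the identity of \cite[Theorem 2.1]{Fu} for the Schr\"odinger operator, written for time-harmonic functions.

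\begin{lemma}\label{identity}
Let $\Phi,m$ be smooth, $\varphi\in C^2$ and $v=e^\Phi\varphi$. Put
$$\Psi=-\Delta\Phi-m,\quad A=|\nabla\Phi|^2+\lambda^2+m,\quad I_1=\Delta v+Av,\quad I_2=-2\nabla\Phi\cdot\nabla v+\Psi v.$$
Then $e^\Phi P\varphi=I_1+I_2$ and
\begin{equation}\label{id}
I_1I_2+\dv Z=2\Phi''(\nabla v,\nabla v)+m|\nabla v|^2+Bv^2,
\end{equation}
where
\begin{align*}
Z&=2(\nabla\Phi\cdot\nabla v)\nabla v-|\nabla v|^2\nabla\Phi-\Psi v\nabla v+\tfrac12v^2\nabla\Psi+Av^2\nabla\Phi,\\
B&=2\Phi''(\nabla\Phi,\nabla\Phi)-mA+\nabla m\cdot\nabla\Phi+\tfrac12\Delta\Psi.
\end{align*}
\end{lemma}

\begin{proof}
The first assertion is the product rule. For the second, add the identities
\begin{align*}
-2(\nabla\Phi\cdot\nabla v)\Delta v&=-\dv\big(2(\nabla\Phi\cdot\nabla v)\nabla v-|\nabla v|^2\nabla\Phi\big)+2\Phi''(\nabla v,\nabla v)-\Delta\Phi|\nabla v|^2,\\
\Psi v\Delta v&=\dv\big(\Psi v\nabla v-\tfrac12v^2\nabla\Psi\big)-\Psi|\nabla v|^2+\tfrac12v^2\Delta\Psi,\\
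AvI_2&=-\dv(Av^2\nabla\Phi)+(\nabla A\cdot\nabla\Phi-mA)v^2.\qedhere
\end{align*}
\end{proof}

We recall the Rellich identity on a bounded Lipschitz domain $D$ with outer normal $\nu$ (see \cite[Chapter 5]{Ne} and \cite{JK}). If $v\in\cH(D)$, then $\partial_\nu v\in L^2(\partial D)$, and for smooth $\Phi$,
$$\int_{\partial D}\partial_\nu\Phi\,|\partial_\nu v|^2=\int_D\big[2(\nabla\Phi\cdot\nabla v)\Delta v+2\Phi''(\nabla v,\nabla v)-\Delta\Phi|\nabla v|^2\big].$$
This justifies the integration of \eqref{id}. Since $\frac12(I_1+I_2)^2\ge I_1I_2+|\nabla\Phi\cdot\nabla v|^2-\frac12\Psi^2v^2$, we obtain the following.

\begin{corollary}\label{basic}
Let $\varphi\in\cH(D)$. Suppose that $\Phi,m$ are smooth near $\supp\varphi$ and that $\partial_\nu\Phi\le0$ a.e.\ on $\partial D\cap\supp\varphi$. Then
$$\frac12\int_De^{2\Phi}|P\varphi|^2\ge\int_D\Big[2\Phi''(\nabla v,\nabla v)+m|\nabla v|^2+|\nabla\Phi\cdot\nabla v|^2+\big(B-\tfrac12\Psi^2\big)v^2\Big].$$
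\end{corollary}

The second application is a three-ball inequality of a standard kind (compare \cite{AEWZ}).

\begin{lemma}\label{three}
Let $0\le\lambda\le3$, $0<R_1<R_2<R_3$ and $D_i=D\cap B(X_0,R_i)$. Suppose that $B(X_0,R_1)\subset D$ and that $(X-X_0)\cdot\nu\ge0$ a.e.\ on $\partial D\cap B(X_0,R_3)$. Then there is $C=C(R_1,R_2,R_3)$ such that, for $\varphi\in\cH(D)$ and $0<\epsilon<1$,
$$\|\varphi\|_{H^1(D_2)}\le\epsilon\|\varphi\|_{L^2(D_3)}+C\epsilon^{-C}\big(\|\varphi\|_{L^2(D_1)}+\|P\varphi\|_{L^2(D_3)}\big).$$
\end{lemma}

\begin{proof}
Let $R=|X-X_0|$, $\Phi=\mu/R$ and $m=3\mu/R^3$. On $R_1/4\le R\le R_3$ we have $2\Phi''+m\ge\mu R^{-3}$ and $B-\Psi^2/2\ge\mu^3R^{-7}-C\mu^2$. Fix $R_2<R'<R''<R_3$. Apply Corollary \ref{basic} to $\zeta\varphi$, where the cut-off $\zeta$ equals $1$ for $R_1/2\le R\le R'$ and is supported in $R_1/4\le R\le R''$. With Caccioppoli's inequality, this gives for large $\mu$
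$$\|\varphi\|_{H^1(D_2)}\le Ce^{-\mu(1/R_2-1/R')}\|\varphi\|_{L^2(D_3)}+Ce^{4\mu/R_1}\big(\|\varphi\|_{L^2(D_1)}+\|P\varphi\|_{L^2(D_3)}\big).$$
Take $\mu$ to be a large multiple of $\log(2/\epsilon)$.
\end{proof}

\section{A weight function on a thin ring}

Fix $\alpha\ge1$. We use the cylindrical coordinates
$$X=(\rho\cos z,\rho\sin z,y),\qquad\rho=1-x,\qquad z\in\R/2\pi\mathbb Z,$$
in which
\begin{equation}\label{lap}
\Delta(\rho^{-1/2}f)=\rho^{-1/2}\big(f_{xx}+f_{yy}+\rho^{-2}f_{zz}+\tfrac14\rho^{-2}f\big).
\end{equation}
The function
$$d(x,y)=\tfrac{\sqrt2}3\big[(x+y)^{3/2}+(x-y)^{3/2}\big],\qquad|y|\le x,$$
is convex, increases strictly in $x$ and in $|y|$, and satisfies $|\nabla d|^2=2x$. Fix absolute constants $0<\delta<1/100$ and $d_1,d_2,d_3$ with
\begin{equation}\label{levels}
d(5+7\delta,0)<d_1<d_2<d_3<d(5,1/2).
\end{equation}

We shall choose, in this order, a small $\gamma>0$, a small $\theta\in(0,\gamma^4]$, a large integer $N$, and an integer $M\to\infty$. All statements are meant for sufficiently large $M$. The constants in $O(\cdot)$ are absolute. The constants $C,c>0$ may depend on $\alpha,\gamma,\theta$, but not on $N$ or $M$, while $C_N$ may also depend on $N$. Bounds for derivatives may depend on their order. The symbol $o(\cdot)$ refers to $M\to\infty$. Put
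$$\ell=M^{-1/20},\quad x_*=(5+7\delta)\ell,\quad w(x)=\ell+\theta(x-5\ell),\quad s=\int_{5\ell}^x\frac{dx'}{w(x')},\quad\tau=\frac y{w(x)}.$$
Thus $w=\ell e^{\theta s}$, and $s\ge-6$ for $x\ge0$. The ring will be close to $\{0<y<\min(x,w(x))\}$.

We first define the rate of decay $k$. Let
$$s_0=0,\qquad s_1=\gamma^{-4}\log(\gamma^{1/8}/\ell),\qquad s_{j+1}=s_j+2\pi\gamma^{-7/2}\quad(j\ge1),$$
and let $r(s)=\min_{j\ge0}|s-s_j|$. Set
$$\varrho(s)=\sech s+\gamma^{1/2}\sum_{j\ge1}\sech(s-s_j),\qquad k(s)=M\ell\exp\int_0^s(\gamma^4-\varrho).$$
Then $|\varrho'|\le\varrho\le2$, and all derivatives of $\varrho$ are bounded. Since $\int_\R\sech=\pi$,
\begin{equation}\label{k}
\begin{aligned}
\log k(s)&=\log(M\ell)+\gamma^4s+O(1)&&(-6\le s\le s_1),\\
\log k(s)&=\log k(s_1)+\tfrac12\gamma^4(s-s_1)+O(\gamma^{1/2})&&(s\ge s_1).
\end{aligned}
\end{equation}
In particular $k(s_1)=e^{O(1)}\gamma^{1/8}M$. Also $k\le5M\ell$ for $-6\le s\le0$.

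Let $J$ be the first index with $k(s_J)\ge M^{\alpha+1}$, and let $x_J$ be the value of $x$ at $s=s_J$. By \eqref{k}, $s_J/\log M$ is bounded in terms of $\alpha$ and $\gamma$. We fix $\theta$ so small that $e^{\theta s_J}\le M^{1/40}$. Then $x_J\to0$, and on $[0,x_J]$,
\begin{equation}\label{sizes}
cM\ell\le k\le CM^{\alpha+1},\qquad kw\ge cM\ell^2\to\infty.
\end{equation}

Choose smooth functions $\beta_0(s),\beta_1(s)$ with values in $[0,1]$ and with derivatives $O(1)$, as follows. The function $\beta_0$ equals $1$ for $s\le5\delta$ and $0$ for $s\ge6\delta$. The function $\beta_1$ equals $1$ within distance $5\delta$ of $\{s_1,s_2,\dots\}$, and $0$ beyond distance $6\delta$. Fix a smooth convex function $\Theta$ which vanishes on $(-\infty,0]$ and has $\Theta'(1)=6$. Define
\begin{gather*}
G(s,\tau)=\gamma\Big[\frac{\tau+\tau^2}{16}-8\beta_0(s)\tau-4\beta_1(s)\tau^2\Big],\qquad m=16\gamma\beta_1\frac kw,\\
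\Phi=\Phi^1+\Phi^2,\qquad\Phi^1=-\int_{5\ell}^xk\,dx'+kwG,\qquad\Phi^2=M\ell^2\,\Theta\Big(4-\frac{x+2y}\ell\Big).
\end{gather*}

\begin{lemma}\label{weight}
Let $0\le\lambda\le2M$. In the region $0\le x\le x_J$, $-1/4\le\tau\le1$, the following hold.

{\rm(i)} $ck\le-\Phi_x\le|\nabla\Phi|\le Ck$. If $s\ge0$ and $\tau\ge0$, then $\Phi_x=-k(1+O(\gamma))$, $\Phi_y=O(\gamma)k$ and $\Phi_y\le3\gamma k/16$.

{\rm(ii)} $2\Phi''(\xi,\xi)+m|\xi|^2+|\nabla\Phi\cdot\xi|^2\ge0$ for all $\xi\in\R^3$, and $B-\Psi^2/2\ge1$.

{\rm(iii)} $\Phi_y\ge0$ on $\{y=0,\ x\ge x_*\}$, and $\Phi_y-\Phi_x\le0$ on $\{y=x\}$. If $\tau\ge9/10$, and if $s\le0$ or $r(s)\le5\delta$, then $\Phi_y+2\gamma|\Phi_x|\le0$.

{\rm(iv)} $|\Phi|\le CM\ell^2$ for $x\le7\ell$, and $\Phi\le-cM^{\alpha+1}\ell$ for $s\ge s_J-1$.
\end{lemma}

\begin{proof}
There are three steps.

\step1 We have $w\partial_x=\partial_s-\theta\tau\partial_\tau$ and $w\partial_y=\partial_\tau$. Hence
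\begin{equation}\label{grad}
\Phi^1_x=k(-1+O(\gamma)),\qquad\Phi^1_y=kG_\tau,\qquad(\Phi^2_x,\Phi^2_y)=-M\ell\,\Theta'\cdot(1,2).
\end{equation}
Since $\Phi^2$ vanishes for $s\ge0$, this gives (i). Assertion (iv) follows from the definition of $\Phi$, because $G=O(\gamma)$.

For (iii), note that $G_\tau=\gamma/16$ when $\tau=0$ and $x\ge x_*$. On $y=x$ we have $x\le\ell$, so $\Theta'\ge6$, while $k\le5M\ell$. In the last case $G_\tau\le-7\gamma$. Each claim now follows from \eqref{grad}.

\step2 Let $\mathbf t$ be a unit vector in the $(x,y)$-plane orthogonal to $\nabla\Phi$. We claim that
\begin{equation}\label{plane}
2\Phi''(\mathbf t,\mathbf t)+m\ge c\frac kw,\qquad2\Phi''(\nabla\Phi,\nabla\Phi)-m(|\nabla\Phi|^2+\lambda^2)\ge c\frac{k^3}w.
\end{equation}
Put $\varepsilon=\gamma^4-\varrho$. The Hessian of $\Phi^1$ in $(x,y)$ is $(k/w)S$, where
\begin{gather*}
S_{11}=-\varepsilon+(\varepsilon'+\varepsilon^2)G+2\varepsilon G_s+G_{ss}+O(\theta),\\
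S_{12}=\varepsilon G_\tau+G_{s\tau}+O(\theta),\qquad S_{22}=\gamma/8-8\gamma\beta_1.
\end{gather*}
If $s\le1$, then $m=0$, $S_{11}\ge\sech6-O(\gamma)$, $S_{12}=O(\gamma)$ and $S_{22}=\gamma/8$. Thus $S\ge\gamma/16$. Since $\Phi^2$ is convex in $(x,y)$, \eqref{plane} follows.

Let $s\ge1$. Then $\Phi=\Phi^1$, and the $x$-component of $\mathbf t$ is $O(\gamma)$. The first expression in \eqref{plane} therefore equals $(k/w)(\gamma/4+O(\gamma^2))$. For the second we distinguish two cases.

If $r(s)\ge6\delta$, then $m=0$, $G_s=0$ and $G_\tau\ge\gamma/32$. Since $|\varepsilon'|\le\varrho$ and $\theta\le\gamma^4$, we get
$$wk^{-3}\Phi''(\nabla\Phi,\nabla\Phi)=\varrho(1+O(\gamma))+\tfrac\gamma8G_\tau^2+O(\gamma^4)\ge10^{-4}\gamma^3.$$
If $r(s)\le6\delta$, the same quantity is $\varrho+O(\gamma)\ge\gamma^{1/2}/2$. In this case $\lambda^2=O(\gamma^{-1/4})k^2$ by \eqref{k}, so that $m(|\nabla\Phi|^2+\lambda^2)=O(\gamma^{3/4})k^3/w$. This proves \eqref{plane}.

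\step3 The angular direction is an eigenvector of $\Phi''$, with eigenvalue $-\Phi_x/\rho>0$, and $m\ge0$. The derivatives of $\Phi$ of order $i\ge1$ are bounded by $Ckw^{1-i}$, and those of $m$ of order $i\ge0$ by $Ckw^{-1-i}$. Let $\xi_1$ be the component of $\xi$ along $\nabla\Phi$. By \eqref{plane} and Young's inequality, the quadratic form in (ii) is at least $(ck^2-Ck/w)\xi_1^2$. Likewise,
$$B-\Psi^2/2\ge ck^3/w-Ck^2/w^2-Ck/w^3.$$
Now (ii) follows from \eqref{sizes}.
\end{proof}

\section{Approximate solutions}

\subsection{A mode at the edge of the ring}

Put $\Lambda=M\ell^{3/2}$, so that $M\ell^2=o(\Lambda)$. The next lemma also fixes the frequency $\lambda$.

\begin{lemma}\label{tip}
There are $\lambda=M(1+o(1))$ and an $H^1$ function $u_*$ on $\{|y|<\min(x,w(x)),\ x<x_J\}$ with the following properties.

{\rm(i)} $u_*$ vanishes on $y=0$, on $|y|=\min(x,w(x))$, for $x\ge6\ell$, and on $\{x\ge5\ell,\ |y|\ge\ell/2\}$.

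{\rm(ii)} $\|Pu_*\|_{L^2}\le e^{-c\Lambda}$ and $\|u_*\|_{L^2(\{x<\ell,\,My>1\})}\ge e^{c\Lambda}$.

{\rm(iii)} On $\{10^3\le Mx\le Mx_*+10,\ |My|\le10\}$ we have $Pu_*=0$ and $u_*=yE\sin Mz$, where $E\ge e^{c\Lambda}$ and $|\nabla E|\le CME$.
\end{lemma}

\begin{proof}
Let $\lambda^2$ be the first Dirichlet eigenvalue of $-\Delta+(M^2-\frac14)(1-x)^{-2}$ on the convex set
$$\{(x,\mathbf y)\in\R\times\R^3:\ |\mathbf y|<\min(x,w(x)),\ x<7\ell\}.$$
Let $Y>0$ be the eigenfunction with $\max Y=1$. It is radial in $\mathbf y$, and we write $Y(x,y)$ for its value at $\mathbf y=(y,0,0)$. Put $\ell_0=M^{-2/3}$. A test function at scale $\ell_0$ near the vertex gives $M^2-\frac14\le\lambda^2\le M^2+C\ell_0^{-2}$. Thus $\Delta Y=Q(x)Y$, where
$$2M^2x-C\ell_0^{-2}\le Q(x)\le(2+o(1))M^2x.$$
Fix $\epsilon>0$ so small that $(1+\epsilon)d(5+7\delta,0)<d_1<(1-\epsilon)d_2$.

\step1 The function $d(x,|\mathbf y|)$ is smooth and convex in the open cone. So $e^{-(1-\epsilon)Md}$ is a supersolution for $x\ge C\ell_0$, where also $Q>0$. The maximum principle gives
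\begin{equation}\label{upper}
Y\le Ce^{-(1-\epsilon)Md}.
\end{equation}

\step2 At a maximum point of $Y$ we have $Q\le0$, hence $x\le C\ell_0$. Rescale by $\ell_0$. The boundary continuity estimate in a fixed cone shows that this point lies at distance at least $c\ell_0$ from the boundary. Harnack chains then give
\begin{equation}\label{lower1}
Y\ge c(x/\ell_0)^C\qquad(0<x\le2\ell_0,\ |\mathbf y|\le x/2).
\end{equation}
Put $g(x)=(1+\epsilon)Md(x,0)+4x/\ell_0$. For $2\ell_0\le x\le7\ell$ we have $g'^2-g''\ge\max(0,Q+\pi^2\ell_0^{-2})$. Hence
\begin{equation}\label{lower2}
c\,\frac{\sin(\pi|\mathbf y|/\ell_0)}{\pi|\mathbf y|/\ell_0}\big(e^{-g(x)}-e^{-g(7\ell)}\big)
\end{equation}
is a subsolution in the tube $2\ell_0<x<7\ell$, $|\mathbf y|<\ell_0$. By \eqref{lower1}, it is at most $Y$ on the boundary of the tube if $c$ is small. The first eigenvalue of $-\Delta+Q$ on this proper subdomain is positive. So \eqref{lower2} is a lower bound for $Y$ in the tube.

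\step3 Let $\zeta$ be a smooth function equal to $1$ on $(-\infty,d_2]$ and to $0$ on $[d_3,\infty)$. Set
$$u_*=e^{d_1\Lambda}\,\zeta\big(d(x/\ell,y/\ell)\big)\,\rho^{-1/2}\,yY(x,y)\sin Mz.$$
Property (i) follows from \eqref{levels}. By \eqref{lap}, $P(\rho^{-1/2}yY\sin Mz)=0$. Since $Md(x,y)=\Lambda d(x/\ell,y/\ell)$, the first bound in (ii) follows from \eqref{upper} and Caccioppoli's inequality. The second follows from \eqref{lower1}.

The lower bound for $E$ follows from \eqref{lower1} and \eqref{lower2}, because $\ell/\ell_0+\log M=o(\Lambda)$. The bound for $\nabla E$ follows from Harnack's inequality and the interior gradient estimate for $Y$ on balls of radius $1/M$.
\end{proof}

\subsection{Waves along a sawtooth}

For $\sigma\in\R/2\pi\mathbb Z$ and $\eta\in\R$, put $H_0(\sigma)=\dist(\sigma,2\pi\mathbb Z)$ and
$$U_0=\cos(\sigma+2\eta)-\cos(2\sigma+\eta),\qquad L_0=\partial_\sigma^2+\partial_\eta^2+5.$$
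Then $L_0U_0=0$, and $U_0$ vanishes on the sawtooth $\eta=H_0(\sigma)$. Moreover,
\begin{equation}\label{trans}
\partial_\eta U_0\ge2\cos(7/10)-1>1/2\qquad\text{if }|\sigma-\pi/2|\le1/5,\ |\eta-\sigma|\le1/20.
\end{equation}

We dig a small pit in each tooth. Fix a smooth periodic function $q\ge0$, not identically zero, supported in $|\sigma-\pi/2|\le1/10$, with $q+|q'|\le1/100$. Fix a disc $\cB_0\Subset\{-q(\sigma)<\eta<-q(\sigma)/2\}$, and put
\begin{gather*}
\cC=\{\eta>H_0(\sigma)-q(\sigma)\},\qquad\cB=\{(\sigma,\eta):(\sigma,\eta-H_0(\sigma))\in\cB_0\},\\
\Sigma=\overline\cC\cap\{|\sigma-\pi/2|\le1/2,\ \eta\le3\}.
\end{gather*}
Note that $\eta>0$ in $\cC$ and that $\partial\cC$ is smooth near $\Sigma$.

\begin{lemma}\label{cell}
There is a finite-dimensional space $\mathcal E\subset C_0^\infty(\cB)$ such that the map $(V,g)\mapsto L_0V-g$ from $e^{-\eta}H_0^1(\cC)\times\mathcal E$ to $e^{-\eta}H^{-1}(\cC)$ has a bounded right inverse.
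\end{lemma}

\begin{proof}
On the full cylinder, $e^{-\eta}L_0e^\eta$ has the symbol $6-\mu^2-\xi^2+2i\xi$, with $\mu\in\mathbb Z$ and $\xi\in\R$. Its modulus is bounded below by a positive multiple of $1+\mu^2+\xi^2$. Split $\varphi\in e^\eta H_0^1(\cC)$ by a cut-off in $4\le\eta\le5$. Use this bound for the upper part and the energy estimate for the lower part. We obtain
$$\|e^{-\eta}\varphi\|_{H^1}\le C\|e^{-\eta}L_0\varphi\|_{H^{-1}}+C\|\varphi\|_{L^2(\cC\cap\{\eta<6\})}.$$
The last term is compact. By duality, $L_0:e^{-\eta}H_0^1\to e^{-\eta}H^{-1}$ has closed range, and the annihilator of its range is a finite-dimensional space $\mathcal Z$ of solutions of $L_0\varphi=0$. These solutions are analytic in $\cC$. So if $0\le\zeta\in C_0^\infty(\cB)$ is not zero, the form $\int\zeta\varphi^2$ is positive definite on $\mathcal Z$. With $\mathcal E=\zeta\mathcal Z$, the map is therefore onto.
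\end{proof}

For $i=1,\dots,4$, choose smooth functions $\chi_i(s)\in[0,1]$, with derivatives $O(1)$, such that
$$\chi_i=0\ \text{ if }r(s)\le i\delta,\qquad\chi_i=1\ \text{ if }r(s)\ge(i+\tfrac12)\delta.$$
Fix $0\le j<J$, and let $\mathcal I_j$ be the interval of those $x$ for which $s_j\le s\le s_{j+1}$. Let $K=K_j$ be an integer nearest to $((\lambda^2+k(s_j)^2)/5)^{1/2}$. On $\mathcal I_j$ we put
$$\sigma=K(z-\gamma x),\qquad\eta=K(w(x)-y),\qquad a(x)=\Phi(x,w(x))-M^{1/2}(1-\chi_3),$$
and $p=-a'/K$. By \eqref{k}, \eqref{sizes} and Lemma \ref{weight}(i),
\begin{equation}\label{p}
p=\frac kK(1+O(\gamma)),\qquad p^2+\frac{\lambda^2}{K^2}=5+O(\gamma^{1/4}),\qquad c\ell\le p\le3.
\end{equation}
All derivatives of $p$ with respect to $x/\ell$ are bounded. Here and below the bounds are uniform in $j$. Fix a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{proposition}\label{wave}
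For each $N$ there is a function $U(x,\sigma,\eta)$ on $\mathcal I_j\times\cC$, equal to $U_0$ on $\partial\cC$, with the following properties.

{\rm(i)} On $\mathcal I_j\times\Sigma$, the function $U$ is smooth, its derivatives in $(x/\ell,\sigma,\eta)$ are bounded by $C_N$, and $|\nabla_{\sigma,\eta}(U-U_0)|=O(\gamma^{1/4})$.

{\rm(ii)} The function $u_j=\chi_2\,\chi(\ell^2\eta)\rho^{-1/2}e^aU$ belongs to $H^1$, and $Pu_j=F_j+g_j$. Here $g_j$ is supported in $\{r(s)\ge2\delta,\ (\sigma,\eta)\in\cB\}$. The function $e^{-\Phi}F_j$ is bounded by $C_NM^{C-N/2}$, both in $L^2$ and pointwise over $\Sigma$.
\end{proposition}

\begin{proof}
By \eqref{lap}, $P(\rho^{-1/2}e^aU)=K^2\rho^{-1/2}e^a\cL U$, where $\cL=L+\cN$ and
\begin{align*}
L&=(\theta\partial_\eta-\gamma\partial_\sigma-p)^2+\partial_\eta^2+\rho^{-2}\partial_\sigma^2+K^{-2}(\lambda^2+\tfrac14\rho^{-2}),\\
\cN&=K^{-2}\partial_x^2+2K^{-1}(\theta\partial_\eta-\gamma\partial_\sigma-p)\partial_x-K^{-1}p'.
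\end{align*}
The coefficients of $L$ depend only on $x$. By \eqref{p}, they differ from those of $L_0$ by $O(\gamma^{1/4})$. In the variable $x/\ell$, every term of $\cN$ carries a factor $\hbar=(K\ell)^{-1}\le CM^{-19/20}$.

\step1 We deform the two plane waves in $U_0$. For $\mu=1,2$, we have $Le^{i\mu\sigma+\kappa\eta}=\Pi_\mu(\kappa)e^{i\mu\sigma+\kappa\eta}$, where
$$\Pi_\mu(\kappa)=(\theta\kappa-i\gamma\mu-p)^2+\kappa^2-\mu^2\rho^{-2}+K^{-2}(\lambda^2+\tfrac14\rho^{-2}).$$
This polynomial has a simple root $\kappa_\mu(x)=i(3-\mu)+O(\gamma^{1/4})$. Write $\xi=\operatorname{Im}\kappa_\mu$. The imaginary part of the equation $\Pi_\mu(\kappa_\mu)=0$ gives
\begin{equation}\label{decay}
\operatorname{Re}\kappa_\mu=\frac{p(\theta\xi-\gamma\mu)}{\xi+\theta(\theta\xi-\gamma\mu)}\le-\frac{\gamma p}3.
\end{equation}
Thus both waves decay away from the wall. For a polynomial $Q(\eta)$,
$$L(Qe^{i\mu\sigma+\kappa_\mu\eta})=\big(\Pi_\mu'(\kappa_\mu)Q'+(1+\theta^2)Q''\big)e^{i\mu\sigma+\kappa_\mu\eta},\qquad|\Pi_\mu'(\kappa_\mu)|\ge1.$$
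So $L$ can be inverted on functions of this form, with the normalization $Q(0)=0$, at the cost of one degree. The operator $\cN$ preserves this form and raises the degree by at most two.

Starting from $W_{\mu,0}=e^{i\mu\sigma+\kappa_\mu\eta}$, solve $LW_{\mu,l}=-\cN W_{\mu,l-1}$ for $1\le l<N$. The polynomial in $W_{\mu,l}$ has degree at most $3l$. Its coefficients, and their derivatives in $x/\ell$, are bounded by $C_N\hbar^l$. Put $W=\operatorname{Re}\sum_{l<N}(W_{1,l}-W_{2,l})$. Since $\hbar\ell^{-6}\le M^{-1/2}$, we obtain
\begin{equation}\label{W}
|\cL W|\le C_N\hbar^N(1+\eta)^{3N}e^{-\gamma p\eta/3}\le C_NM^{-N/2}e^{-\gamma p\eta/3}\qquad(0\le\eta\le2\ell^{-2}).
\end{equation}
In the same range, $W$ and its first derivatives are bounded by $C_NM^Ce^{-\gamma p\eta/3}$.

\step2 We restore the boundary condition. Let $\zeta(\eta)=1-\chi(\eta-3)$. Then
$$\cL\big(U_0+\zeta(W-U_0)\big)=\zeta\cL W+f,\qquad f=(1-\zeta)\cL U_0+[\cL,\zeta](W-U_0).$$
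The function $f$ is smooth and is supported in $\eta\le5$. It is $O(\gamma^{1/4})$, together with each derivative in $(\sigma,\eta)$, and its derivatives in $x/\ell$ are bounded.

By Lemma \ref{cell} and a Neumann series, the map $(V,g)\mapsto LV-g$ has a right inverse of norm $O(1)$ which depends smoothly on the coefficients of $L$. Use it to solve
$$LV_0-g^0=-f,\qquad LV_l-g^l=-\cN V_{l-1}\quad(1\le l<N).$$
Then $V_l$ and its derivatives in $x/\ell$ are bounded by $C_N\hbar^l$ in $e^{-\eta}H_0^1(\cC)$, and $V_0=O(\gamma^{1/4})$ in this space. Apply elliptic regularity successively to these equations and to their $x$-derivatives. It gives the same bounds in each $C^i$ norm near $\Sigma$. Set
$$U=U_0+\zeta(W-U_0)+\sum_{l<N}V_l.$$
Then (i) holds, and
$$\cL U=\sum_{l<N}g^l+\zeta\cL W+\cN V_{N-1}.$$
Since $\cN$ has order one in $(\sigma,\eta)$, the last term is bounded by $C_N\hbar^N$ in $e^{-\eta}L^2(\cC)$, and pointwise on $\Sigma$.

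\step3 The terms $g^l$ give $g_j$. The support of $u_j$ lies in $9/10\le\tau\le1$. There, Lemma \ref{weight}(i) and \eqref{p} give
$$a-\Phi\le\tfrac14\gamma p\eta-M^{1/2}(1-\chi_3).$$
Since $K\le M^C$, the contributions of $\zeta\cL W$ and $\cN V_{N-1}$ to $F_j$ satisfy the required bounds. The terms containing a derivative of $\chi(\ell^2\eta)$ are supported in $\eta\ge\ell^{-2}$, and gain a factor $e^{-\gamma p\eta/12}\le e^{-c/\ell}$. The terms containing a derivative of $\chi_2$ are supported where $\chi_3=0$, and gain a factor $e^{-M^{1/2}}$. This proves (ii).
\end{proof}

\subsection{Moving a wall onto a zero set}

\begin{lemma}\label{move}
Let $h_-\le h_0\le h_-+1/50$ be smooth functions of $\xi$ in an open subset of $\R^2$. On the set $\{h_-(\xi)\le\eta\le h_0(\xi)+1/50\}$, let $F\in C^2$ and $f\in C^1$ satisfy
$$F|_{\eta=h_0}=0,\quad F_\eta\ge\tfrac14,\quad\|\nabla F\|_{C^1}\le C_0,\qquad f|_{\eta=h_-}=0,\quad|\nabla f|\le\epsilon\le\tfrac18.$$
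Then the zero set of $F+f$ is a $C^1$ graph $\eta=h_1(\xi)$, and
$$|h_1-h_0|\le8\epsilon(h_0-h_-),\qquad|\nabla(h_1-h_0)|\le C(C_0)\epsilon.$$
\end{lemma}

\begin{proof}
We have $(F+f)_\eta\ge1/8$, and $|F+f|\le\epsilon(h_0-h_-)$ at $\eta=h_0$. This gives the unique zero and the first bound. For the second, extend $F$ and $f$ locally as $C^1$ functions and differentiate the two implicit equations.
\end{proof}

Apply the lemma with $\xi=(Kx,\sigma)$, $|\sigma-\pi/2|<1/5$, and with $h_0=H_0$, $h_-=H_0-q$, $F=U_0$, $f=U-U_0$. Its hypotheses follow from \eqref{trans} and Proposition \ref{wave}(i). We extend the resulting graph by $H_0$, and obtain a function $H_1(x,\sigma)$ such that
\begin{equation}\label{H1}
U|_{\eta=H_1}=0,\qquad|H_1-H_0|\le q/8,\qquad|\partial_\sigma H_1|\le5/4,\qquad K^{-1}\partial_xH_1=o(1).
\end{equation}
The last bound follows from $\partial_xH_1=-U_x/U_\eta$. For $|\sigma-\pi/2|\le1/2$, the function $H_1$ is smooth, and its derivatives in $(x/\ell,\sigma)$ are bounded by $C_N$.

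\section{Global Carleman estimate on a corrugated ring}

Let $\chi_0(x)\in[0,1]$ be smooth, supported in $2000\le Mx\le Mx_*$, and equal to $1$ for $2001\le Mx\le Mx_*-1$. We require that $|\chi_0'|\le2M$ and that its derivatives in $Mx$ be bounded. On $\mathcal I_j$ put
$$\widehat H=\chi_1\big[(1-\chi_4)H_1+\chi_4(H_0-q)\big].$$
Then $0\le\widehat H\le\pi$. Define a floor and a roof by
$$\widehat h_-=-\frac{\chi_0(x)q(Mz)}M,\qquad
\widehat h_+=\begin{cases}\min(x,w(x)),&x\le5\ell,\\ w(x)-K_j^{-1}\widehat H\big(x,K_j(z-\gamma x)\big),&x\in\mathcal I_j.\end{cases}$$
Both have Euclidean gradient at most $2$. They bound the Lipschitz domain
$$\hD=\{0<x<x_J,\ \widehat h_-<y<\widehat h_+\}.$$
The observation set $\cO\subset\hD$ lies in the pits. It is the union of
$$\{2001<Mx<Mx_*-1,\ (Mz,My)\in\cB_0\}$$
and of the sets $\{x\in\mathcal I_j,\ r(s)>5\delta,\ (\sigma,\eta)\in\cB\}$, $0\le j<J$.

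\begin{theorem}\label{carleman}
There is a constant $C$, independent of $N$ and $M$, such that for all $\varphi\in\cH(\hD)$,
\begin{equation}\label{global}
\|e^\Phi\varphi\|_{L^2(\hD)}\le M^C\big(\|e^\Phi P\varphi\|_{L^2(\hD)}+\|e^\Phi\varphi\|_{L^2(\cO)}\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $\Gamma$ be the union of the part of the floor where $x\le x_*$ and the part of the roof where $s\ge0$ and $r(s)\ge5\delta$. Denote by $\mathcal R$ the sum of the two norms on the right of \eqref{global}.

\step1 We have $\partial_\nu\Phi\le0$ a.e.\ on $\partial\hD\setminus\Gamma$. Indeed, on $x=x_J$ this says $\Phi_x\le0$. On the rest of the floor and on $y=x$ it is part of Lemma \ref{weight}(iii). On the remaining roof, $\partial_\nu\Phi$ has the sign of $\Phi_y-\Phi_x\partial_x\widehat h_+$. By \eqref{H1},
$$|\partial_x\widehat h_+|\le\theta+\tfrac54\gamma+o(1)\le2\gamma$$
there, so Lemma \ref{weight}(iii) applies again. Corollary \ref{basic} and Lemma \ref{weight}(ii) now give
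\begin{equation}\label{away}
\|e^\Phi\varphi\|_{L^2(\hD)}\le\|e^\Phi P\varphi\|_{L^2(\hD)}\qquad\text{if $\varphi$ vanishes near }\Gamma.
\end{equation}

\step2 Let $X_1\in\Gamma$. Put $K=M$ if $X_1$ is on the floor, and $K=K_j$ if it is on the roof over $\mathcal I_j$. We claim that, for $0<\epsilon<1$,
\begin{equation}\label{local}
e^{\Phi(X_1)}\|\varphi\|_{H^1(\hD\cap B(X_1,1/K))}\le M^C\big(\epsilon\|e^\Phi\varphi\|_{L^2(\hD)}+\epsilon^{-C}\mathcal R\big).
\end{equation}
Measure lengths in units of $1/K$. The frequency becomes $\lambda/K\le3$. By Lemma \ref{weight}(i), $\Phi$ has bounded oscillation within any bounded distance of $X_1$.

Suppose first that $X_1$ is on the roof, or on the floor with $Mx\ge10^3$. Let $X_0\in\hD$ be at vertical distance $100$ from $X_1$. In $B(X_0,102)$ the boundary is part of a graph of slope at most $2$ and oscillation at most $4$. For a boundary point $X$ in this ball, the vertical component of $X-X_0$ therefore has length at least $96$, and the horizontal one at most $35$. Hence $(X-X_0)\cdot\nu\ge0$, and Lemma \ref{three} applies with radii $1/2$, $101$, $102$.

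Suppose next that $X_1$ is on the floor with $Mx<10^3$. Take $X_0$ with $(Mx,My)=(3,1)$ and with the same angle as $X_1$. In $B(X_0,1200)$ the domain coincides with the convex set $\{0<y<1-\rho\}$. So Lemma \ref{three} applies with radii $1/2$, $1100$, $1200$.

In both cases, $B(X_0,1/2)$ can be joined to a ball in $\cO$ by a chain of interior balls. One moves horizontally until one faces a pit, and then vertically into it. The number of balls is bounded, and their radii are bounded below, independently of $N$ and $M$. Apply Lemma \ref{three} along this chain, with successively higher powers of $\epsilon$. Returning to the original scale, we obtain \eqref{local}.

\step3 Cover $\Gamma$ by at most $M^C$ balls of the form $B(X_1,1/(2K))$, with $X_1\in\Gamma$. Multiplying the corresponding cut-offs, we find a smooth $\zeta\in[0,1]$ that vanishes near $\Gamma$, equals $1$ outside the doubled balls, and has $C^2$ norm at most $M^C$. Apply \eqref{away} to $\zeta\varphi$. Estimate $(1-\zeta)\varphi$ and $[P,\zeta]\varphi$ by \eqref{local}. This gives
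$$\|e^\Phi\varphi\|_{L^2(\hD)}\le M^C\big(\epsilon\|e^\Phi\varphi\|_{L^2(\hD)}+\epsilon^{-C}\mathcal R\big).$$
The choice $\epsilon=\frac12M^{-C}$ proves \eqref{global}.
\end{proof}

\section{Proof of the main results}

We first construct one ring together with its quasimode.

\begin{proposition}\label{ring}
For every large integer $M$ there is a domain
$$D=\{0<x<x_J,\ h_-(x,z)<y<h_+(x,z)\},$$
where $x_J+\|h_\pm\|_{L^\infty}=o(1)$ and the Lipschitz functions $h_\pm$ satisfy a.e.
\begin{equation}\label{cone}
|\nabla_{x,z}h_\pm|\le2,\qquad(\partial_x+\gamma\partial_z)h_+\ge\tfrac34\theta,\qquad(\partial_x+\gamma\partial_z)h_-\le\tfrac14\theta.
\end{equation}
Moreover, there is a non-zero $\psi\in\cH(D)$, vanishing near $x=x_J$, such that
$$\|(\Delta+\lambda^2)\psi\|_{L^2(D)}\le e^{-M^{\alpha+1/2}}\|\psi\|_{L^2(D)},\qquad\lambda=M(1+o(1)).$$
\end{proposition}

\begin{proof}
Extend each $u_j$ by zero outside $\mathcal I_j$, and put $F=Pu_*+\sum_jF_j$ on $\hD$. We have $J\le C\log M$. By Lemma \ref{weight}(iv), Lemma \ref{tip} and Proposition \ref{wave},
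$$\|e^{-\Phi}F\|_{L^2(\hD)}\le C_NM^{C-N/2}.$$
Let $\cP\subset\hD$ be the deep part of the pits. It consists of the points with $My<-\chi_0q(Mz)/2$, and the points with $s\ge0$, $r(s)>3\delta/2$ and $\eta<H_0-q/2$. Then $\overline\cO\subset\cP$, and each $g_j$ vanishes on $\hD\setminus\cP$.

\step1 By Theorem \ref{carleman}, the linear functional
$$(e^\Phi P\varphi,\ e^\Phi\varphi|_\cO)\longmapsto-\int_{\hD}F\varphi,\qquad\varphi\in\cH(\hD),$$
is well defined and has norm at most $C_NM^{C-N/2}$. The Riesz theorem gives $v\in L^2(\hD)$ and $g\in L^2(\cO)$ such that $\int vP\varphi=\int(g-F)\varphi$ for all $\varphi\in\cH(\hD)$. Since the Dirichlet Laplacian is self-adjoint,
\begin{equation}\label{v}
v\in\cH(\hD),\qquad Pv=g-F,\qquad\|e^{-\Phi}v\|_{L^2(\hD)}\le C_NM^{C-N/2}.
\end{equation}
Consequently $u=u_*+\sum_ju_j+v$ belongs to $H^1(\hD)$, and $Pu=0$ outside $\cP$.

\step2 Consider the following windows in the closure of $\hD$, with angles taken modulo $2\pi$:
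\begin{gather*}
\{x\in\mathcal I_j,\ r(s)>15\delta/4,\ |\sigma-\pi/2|<1/5,\ \eta\le2\},\\
\{1999<Mx<Mx_*+1,\ |Mz-\pi/2|<1/5,\ My\le1\}.
\end{gather*}
Near these windows the boundary is smooth, with bounds $C_N$ at the scales $1/K_j$ and $1/M$ respectively. Also $|F|\le C_NM^{C-N/2}e^\Phi$ near the roof windows, and $F=0$ near the floor windows.

Let $\zeta$ be a smooth function that vanishes within distance $M^{-C}$ of $\cO$, equals $1$ outside $\cP$, and has gradient at most $M^C$. Put $\widetilde v=\zeta v$. The interior and boundary $W^{2,4}$ estimates \cite[Chapter 9]{GT}, at the scales above, give on the windows
\begin{equation}\label{point}
|\widetilde v|+|\nabla\widetilde v|\le C_NM^{C-N/2}e^\Phi.
\end{equation}
They also show that $\widetilde v$ is $C^1$ up to the boundary there. The exponent $C$ does not depend on $N$. We now fix $N$ so large that the factors $C_NM^{C-N/2}$ in \eqref{v} and \eqref{point} are at most $M^{-2}$.

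\step3 We move the walls. On a roof window we have $u_*=0$, $\chi_1=\chi_2=\chi_3=1$ and $|a-\Phi|\le C$. Outside $\cP$,
$$u=\rho^{-1/2}e^a(U+f),\qquad f=\rho^{1/2}e^{-a}\widetilde v.$$
Here $U$ vanishes on $\eta=H_1$ and $f$ vanishes on $\eta=\widehat H$. By \eqref{point}, the gradient of $f$ in $(Kx,\sigma,\eta)$ is $o(1)$. In view of \eqref{trans} and Proposition \ref{wave}(i), Lemma \ref{move} applies to $U+f$. Its zero set is a graph $\eta=H_2$, with
$$|H_2-H_1|\le o(1)(H_1-\widehat H),\qquad|\nabla_{Kx,\sigma}(H_2-H_1)|=o(1).$$
Near the sides of the window $H_2=H_1=\widehat H$, so we may put $H_2=\widehat H$ outside the windows. Define $h_+$ as $\widehat h_+$ was defined, with $H_2$ in place of $\widehat H$.

On a floor window, outside $\cP$, we have
$$u=M^{-1}E\sin Mz\,(My+f),\qquad f=\frac{M\widetilde v}{E\sin Mz}.$$
By Lemma \ref{tip}(iii), Lemma \ref{weight}(iv) and \eqref{point}, the gradient of $f$ in $(Mx,Mz,My)$ is $o(1)$. Lemma \ref{move} gives a zero graph $y=h_-$ with $|h_-|\le o(1)|\widehat h_-|$ and $|\nabla h_-|=o(1)$. Put $h_-=0$ outside the windows.

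The resulting domain $D$ is contained in $\hD$. By \eqref{H1} and the bounds just obtained, it does not meet $\cP$. So $Pu=0$ in $D$. On the moved parts of the boundary, $u=0$ by construction. On the other parts, each of $v$, $u_*$ and $u_j$ has zero trace, by \eqref{v}, Lemma \ref{tip}(i) and \eqref{H1}. Hence $u\in\cH(D)$.

The vector field $\partial_x+\gamma\partial_z$ annihilates $\sigma=K_j(z-\gamma x)$ for every $j$. Therefore, on $\mathcal I_j$,
$$(\partial_x+\gamma\partial_z)h_+=\theta-K_j^{-1}\partial_xH_2=\theta+o(1).$$
For $x\le5\ell$ this derivative equals $1$ or $\theta$. Together with \eqref{H1} and the gradient bounds above, this proves \eqref{cone}.

\step4 Let $\psi$ be the product of $u$ and a cut-off in $s$ which equals $1$ for $s\le s_J-\delta/2$ and $0$ for $s\ge s_J-\delta/4$. For $s\ge s_J-\delta$ we have $u=v$. So \eqref{v}, Lemma \ref{weight}(iv) and Caccioppoli's inequality give
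$$\|P\psi\|_{L^2(D)}\le M^Ce^{-cM^{\alpha+1}\ell}\le e^{-M^{\alpha+1/2}}.$$
For $x<\ell$ we have $\psi=u_*+v$. Hence $\|\psi\|_{L^2(D)}\ge e^{c\Lambda}-e^{CM\ell^2}\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasi}]
Let $n=3$, and take integers $M_j\to\infty$, $j\ge2$. Dilate the ring of Proposition \ref{ring} with $M=M_j$ by the factor $(1-x_J)^{-1}=1+o(1)$. Its inner wall then lies on the cylinder $\rho=1$. Translate it by $2^{-j}$ in the $y$-direction, and call the result $D_j$. If $M_j$ is large enough, then
$$D_j\subset\{1<\rho<1+2^{-j},\ |y-2^{-j}|<2^{-j-2}\}.$$
Let $\Omega$ be the union of $\{\rho<1,\ |y|<1\}$, the rings $D_j$, and their open inner walls. This set is open, bounded and connected. Put $\Gamma_0=\{\rho=1,\ y=0\}$.

We check that $\Omega$ is Lipschitz. In the coordinates $(x,y,z)$, let $\mathbf e=(1,\theta/2,\gamma)$. By \eqref{cone}, both $h_+-y$ and $y-h_-$ increase along any curve whose velocity is within $\theta/16$ of $\mathbf e$. After the dilation this remains true with $\theta/32$, for all $j$, if the $M_j$ are large. Such a curve can leave a ring only through its inner wall, and it then enters the cylinder.

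The coordinates are smooth near $\rho=1$. So each $X_0\in\partial\Omega$ with $|y|\le1/2$ has a neighborhood $\mathcal U$ and a truncated open Euclidean cone $\mathcal K$ such that $(\Omega\cap\mathcal U)+\mathcal K\subset\Omega$. This means that, near $X_0$, the set $\Omega$ is the region above a Lipschitz graph in the direction of the axis of $\mathcal K$. Near the other boundary points, $\Omega$ coincides with the cylinder.

Transport $\psi$ to $D_j$, extend it by zero and normalize it. Since $\psi$ vanishes near the inner wall, this gives $\psi_j\in\cH(\Omega)$. It satisfies $\|(\Delta+\lambda_j^2)\psi_j\|_{L^2(\Omega)}\le e^{-M_j^{\alpha+1/2}}$ with $\lambda_j=M_j(1+o(1))$. This proves the theorem for $n=3$.

For $n>3$, use the Lipschitz domain $\Omega\times(0,\pi)^{n-3}$ and the set $\Gamma_0\times[0,\pi]^{n-3}$. Multiply $\psi_j$ by the normalized first Dirichlet eigenfunction of the cube, and replace $\lambda_j^2$ by $\lambda_j^2+n-3$.
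\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use Theorem \ref{quasi} with $\alpha=3$, and let $\varphi_j(t)=e^{t\Delta/(1-ib)}\psi_j$. The semigroup is contractive, so Duhamel's formula gives
$$\|\varphi_j(t)-e^{-t\lambda_j^2/(1-ib)}\psi_j\|_{L^2(\Omega)}\le Te^{-\lambda_j^3},\qquad0\le t\le T.$$
For large $j$ the function $\psi_j$ vanishes on $\omega$. Thus \eqref{obs} would imply
$$e^{-T\lambda_j^2}\le(T+CT^{3/2})e^{-\lambda_j^3},$$
which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), let $f_j$ be the spectral projection of $\psi_j$ on $[\lambda_j^2-1,\lambda_j^2+1]$. Then $\|\psi_j-f_j\|_{L^2(\Omega)}\le e^{-\lambda_j^\alpha}$, and $\psi_j=0$ on $\omega$ for large $j$.

For (ii), take the obstacle $\{1\le\rho\le3,\ |y|\le1\}\setminus\Omega$, with $\Omega$ as constructed above. It is Lipschitz and has connected complement. The function $\psi_j$ has bounded support, so it is the outgoing Dirichlet solution with source $(\Delta+\lambda_j^2)\psi_j$. Both functions are supported in $B(0,4)$, and the lower bound follows.
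\end{proof}

\end{document}
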